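\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclarePairedDelimiter{\nrm}\lVert\rVert
\DeclarePairedDelimiter{\abs}\lvert\rvert
\DeclarePairedDelimiter{\ip}\langle\rangle
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The converse of Maurey's extension theorem]{Euclidean structures and the converse of Maurey's extension theorem}
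\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space $X$ has type $2$ if and only if every bounded operator from a subspace of $X$ into a space with cotype $2$ extends to $X$. This solves the Maurey extension problem. As targets it suffices to take the subspaces of $\ell^p$ for a single $p\in[1,2)$. The proof rests on a description of the Gaussian Euclidean structure in terms of lattice square functions on subspaces.

We conclude with two counterexamples, which settle two related converse problems. There is a space without type $2$ in which all Hilbert space-valued operators extend from subspaces. There is also a reflexive space without cotype $2$ into which every operator from $c_0$ is $2$-summing.
\end{abstract}

\maketitle

\section*{Introduction}

An operator defined on a subspace of a Hilbert space always extends to the whole space, and many arguments for Banach space operators succeed by locating a Hilbert space in the background. Two classical theorems provide one. Let $X$ have type $2$ and let $Y$ have cotype $2$.
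\begin{enumerate}[(i)]
\item Every bounded operator from $X$ to $Y$ factors through a Hilbert space (Kwapie\'n \cite{Kw72}).
\item Every bounded operator from a subspace of $X$ to $Y$ has a bounded extension to $X$ (Maurey \cite{Ma74a}).
\end{enumerate}
Kalton, Lorist and Weis \cite{KLW23} developed the Hahn--Banach argument behind these theorems into a general method. It is based on \emph{Euclidean structures}, which are norms on the spaces $X^n$ modelled on Gaussian sums and square functions. One outcome is a Kwapie\'n--Maurey theorem for $\gamma$-bounded families of operators \cite[Theorem 2.1.2]{KLW23}.

In these results type and cotype are sufficient conditions. We will determine to what extent they are necessary. We say that $X$ has the \emph{Maurey extension property} if the conclusion of (ii) holds for all $Y$ with cotype $2$, and that $X$ has the \emph{Hilbert extension property} if it holds for all Hilbert spaces $Y$. There are three natural questions.
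\begin{enumerate}[(a)]
\item Does the Maurey extension property imply type $2$?
\item Does the Hilbert extension property imply type $2$?
\item Suppose that every operator from $X$ to $L^1$ factors through a Hilbert space or, equivalently, that every operator from $c_0$ to $X^*$ is $2$-summing. Must $X^*$ have cotype $2$?
\end{enumerate}
We show that the answer to (a) is yes (Theorem \ref{thm:main}), and that the answers to (b) and (c) are no (Theorems \ref{thm:hilbertext} and \ref{thm:DPR}).

\bigskip

The positive result comes from a comparison of two Euclidean structures. In a Banach lattice with finite cotype, Gaussian sums are equivalent to square functions. We prove that a version of this holds in \emph{every} space with nontrivial type, provided one may pass to subspaces:
\begin{equation}\label{eq:intro}\tag{1}
 \Bigl(\E\Bigl\|\sum_k\gamma_kx_k\Bigr\|^2\Bigr)^{1/2}\simeq\sup\,\Bigl\|\Bigl(\sum_j\abs{Ty_j}^2\Bigr)^{1/2}\Bigr\|_{L^1}.
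\end{equation}
The supremum is taken over all $\mb y=\mb A\mb x$ with $\mb A$ a contractive scalar matrix, and all contractions $T\colon\spn\{y_j\}\to L^1$ (see Theorem \ref{thm:square}). The usual low $M^*$-estimate detects one dimension at a time and therefore leads only to \emph{weak} type $2$. To prove \eqref{eq:intro} we use a version of it in which all dimensions are present at once and are summed in $\ell^1$. The two counterexamples also depend on the interaction of many dimensions of very different size.

\subsection*{The history of the problems}
Milman and Pisier \cite{MP86} showed that the Hilbert extension property implies weak type $2$, see also \cite{Pi89}. The converse of this implication fails by an example of Su\'arez de la Fuente \cite{Su20}. The closest earlier work on (a) is that of Casazza and Nielsen \cite{CN03}, who call it the Maurey extension problem. They proved that the Maurey extension property implies the hypothesis of (c). From this they obtained a positive answer for spaces with the Gordon--Lewis property, in particular for Banach lattices, and more generally for spaces with the Gaussian average property.

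A positive answer to (c) would thus have given a positive answer to (a). The spaces into which all operators from $c_0$ are $2$-summing were studied by Dubinsky, Pe\l czy\'nski and Rosenthal \cite{DPR72}. They include all spaces with cotype $2$ by \cite{Ma74b}, and the converse is recorded as open in \cite{CN03}. Talagrand \cite{Ta92} proved that the weaker Orlicz property does not imply cotype $2$. To our knowledge (a), (b) and (c) had all remained open.

\subsection*{Structure of the paper}
In Section \ref{sec:square} we prove \eqref{eq:intro}, and in Section \ref{sec:converse} we use it to answer (a). Sections \ref{sec:ext} and \ref{sec:fact} contain the counterexamples for (b) and (c). They are independent of Section \ref{sec:converse} and of each other.

\subsection*{Notation and conventions}
Scalars may be real or complex, and operators are bounded and linear. We write $\abs{\cdot}$ and $(\cdot\,|\,\cdot)$ for the norm and inner product of a Hilbert space, and $\nrm{\cdot}_{\HS}$ for the Hilbert--Schmidt norm. The $\gamma_k$ are independent standard Gaussians with $\E\abs{\gamma_k}^2=1$, and the $\varepsilon_k$ are independent real random signs. Scalar matrices act on $\mb x=(x_1,\dots,x_n)\in X^n$ in the natural way and carry the Euclidean operator norm. The operator \emph{associated} to $\mb x$ is $u\colon\ell^2_n\to X$ with $ue_k=x_k$.

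We use the following standard facts without further comment.
\begin{itemize}
\item If $\sum_j\abs{\ip{y_j,x^*}}^2\le\sum_k\abs{\ip{x_k,x^*}}^2$ for all $x^*\in X^*$, then $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$.
\item Finite dimensional Hilbert spaces embed isometrically into $L^p$. Finite dimensional subspaces of $L^p$ are $2$-isomorphic to subspaces of $\ell^p$.
\item For each finite dimensional $E\subseteq X$ there is a closed subspace $X'$ of finite codimension with $\nrm x\le2\nrm{x+x'}$ for $x\in E$ and $x'\in X'$.
\item The unit sphere of a $d$-dimensional space has a $\delta$-net with at most $(1+2/\delta)^{2d}$ points.
\end{itemize}

\section{Square functions on subspaces}\label{sec:square}

In this section we will first recall the Euclidean structures that we need. Then we prove a low $M^*$-estimate for several dimensions at once and deduce \eqref{eq:intro}.

\subsection*{Euclidean structures}
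Following \cite{KLW23}, a Euclidean structure $\alpha$ on $X$ is a family of norms on the spaces $X^n$ such that $\nrm{(x)}_\alpha=\nrm x$ and $\nrm{\mb A\mb x}_\alpha\le\nrm{\mb A}\nrm{\mb x}_\alpha$. The Gaussian structure and its dual are
\[
 \nrm{\mb x}_\gamma=\Bigl(\E\Bigl\|\sum_k\gamma_kx_k\Bigr\|^2\Bigr)^{1/2},\qquad
 \nrm{\mb x}_{\gamma^*}=\sup_{\nrm{\mb x^*}_\gamma\le1}\Bigl|\sum_k\ip{x_k,x_k^*}\Bigr|,
\]
where $\mb x^*\in(X^*)^n$. By Pisier's $K$-convexity theorem \cite{Pi82}, these are equivalent if $X$ has nontrivial type (see \cite[Section 7.4]{HNVW17}). On $L^1$ we have the structure $\nrm{\mb f}_{\ell^2}=\nrm{(\sum_k\abs{f_k}^2)^{1/2}}_{L^1}$, which satisfies
\begin{equation}\label{eq:L1}
 \E\Bigl\|\sum_k\gamma_kf_k\Bigr\|_{L^1}\le\nrm{\mb f}_{\ell^2}\le\sqrt2\;\E\Bigl\|\sum_k\gamma_kf_k\Bigr\|_{L^1}.
\end{equation}

The next lemma, which produces Hilbert spaces, will be used in both counterexamples.

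\begin{lemma}\label{lem:HB}
Let $\Phi\colon X\to[0,\infty)$ be positively homogeneous. Suppose that $\sum_j\Phi(y_j)^2\le\sum_k\nrm{x_k}^2$ whenever $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$. Then there is a Hilbertian seminorm on $X$ with $\Phi(x)\le\nrm x_0\le4\nrm x$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $\nrm{\mb y}_\alpha$ be the infimum of $(\sum_k\nrm{x_k}^2)^{1/2}$ over all such representations of $\mb y$. This is a Euclidean structure. For the triangle inequality, write $\mb A\mb x+\mb A'\mb x'$ as the image of $(\mb x/\sqrt s,\mb x'/\sqrt{1-s})$ under the contraction $[\sqrt s\,\mb A,\sqrt{1-s}\,\mb A']$ and optimize over $s\in(0,1)$. We have
\[
 \sum_j\Phi(y_j)^2\le\nrm{\mb y}_\alpha^2\le\sum_j\nrm{y_j}^2 .
\]
Under exactly these two inequalities, \cite[Lemma 1.2.5]{KLW23} with $\Gamma=\varnothing$ yields the seminorm. That lemma is stated for complex scalars, and its proof also applies to real ones.
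\end{proof}

\subsection*{A low $M^*$-estimate for several dimensions}
We start with a standard consequence of symmetrization and contraction.

\begin{lemma}\label{lem:symm}
Let $g_1,\dots,g_n$ be independent centred Gaussian vectors in a finite dimensional Hilbert space $H$ and put $\xi_j(t)=\re(t\,|\,g_j)$. For every nonempty bounded set $K\subseteq H$ we have
\[
 \E\sup_{t\in K}\sum_j\bigl(\E\abs{\xi_j(t)}-\abs{\xi_j(t)}\bigr)\le2\,\E\sup_{t\in K}\sum_j\xi_j(t).
\]
\end{lemma}

\begin{proof}
By symmetrization with an independent copy, the left-hand side is at most $2\,\E\sup_t\sum_j\varepsilon_j\abs{\xi_j(t)}$. The contraction inequality (see the proof of \cite[Theorem 4.12]{LeT91}) states that
\[
 \E\sup_{a\in A}\sum_j\varepsilon_j\varphi(a_j)\le\E\sup_{a\in A}\sum_j\varepsilon_ja_j
\]
for bounded $A\subseteq\R^n$ and $1$-Lipschitz $\varphi$ with $\varphi(0)=0$. Apply it with $\varphi=\abs{\cdot}$ and note that $(\varepsilon_jg_j)_j$ has the same distribution as $(g_j)_j$.
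\end{proof}

Write $w(K)=\E\sup_{t\in K}\re(t\,|\,g)$, where $g$ is a standard Gaussian vector in $H$. For a single block the next proposition is Milman's low $M^*$-estimate in the form of Pajor and Tomczak-Jaegermann \cite{PT86}. We adapt the proof of that case presented in \cite{Ve15}. The important point is that the left-hand side is an $\ell^1$-sum and the constant does not depend on the number of blocks.

\begin{proposition}\label{prop:lowM}
Let $H=H_0\oplus\dots\oplus H_L$ be an orthogonal decomposition with projections $P_l$. Let $k_0,\dots,k_L$ be positive integers and let $K\subseteq H$ be nonempty and bounded. There are subspaces $G_l\subseteq H_l$ of codimension at most $k_l$ such that
\[
 \sum_{l=0}^L\sqrt{k_l}\,\abs{P_lt}\le4\,w(K),\qquad t\in K\cap(G_0\oplus\dots\oplus G_L).
\]
\end{proposition}

\begin{proof}
Let $g_{l,j}$, for $0\le l\le L$ and $1\le j\le k_l$, be independent and distributed as $k_l^{-1/2}P_lg$. Their sum is a standard Gaussian vector in $H$. With $\xi_{l,j}(t)=\re(t\,|\,g_{l,j})$ and $c=\E\abs{\re\gamma_1}\ge\frac12$ we have
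\[
 \sum_{l,j}\E\abs{\xi_{l,j}(t)}=c\sum_l\sqrt{k_l}\,\abs{P_lt}.
\]
By Lemma \ref{lem:symm} there is a realization of the $g_{l,j}$ such that
\[
 c\sum_l\sqrt{k_l}\,\abs{P_lt}-\sum_{l,j}\abs{\xi_{l,j}(t)}\le2\,w(K),\qquad t\in K.
\]
Take $G_l=H_l\cap\{g_{l,1},\dots,g_{l,k_l}\}^\perp$.
\end{proof}

\subsection*{The comparison with the Gaussian structure}
For $\mb x\in X^n$ define
\[
 \nrm{\mb x}_{\sub}:=\sup\nrm{(Ty_j)_j}_{\ell^2},
\]
where $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$ and $T$ is a contraction from $\spn\{y_j\}$ to an $L^1$-space. If $T$ were required to be a contraction on all of $X$, this would be the $\ell^g$-structure of \cite[Section 1.1]{KLW23}.

\begin{theorem}\label{thm:square}
For every Banach space $X$ and all $\mb x\in X^n$ we have
\[
 \tfrac1{26}\nrm{\mb x}_{\gamma^*}\le\nrm{\mb x}_{\sub}\le\sqrt2\,\nrm{\mb x}_\gamma .
\]
In particular \eqref{eq:intro} holds if $X$ has nontrivial type.
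\end{theorem}

\begin{proof}
The second inequality follows from \eqref{eq:L1}. For the first we may add zeros to $\mb x$ and assume $n=2^{L+1}-1$. Let $u$ be associated to $\mb x$. Taking matrices $\mb A$ with one row shows that $\nrm u\le\nrm{\mb x}_{\sub}$.

Fix $\mb x^*\in(X^*)^n$ with $\nrm{\mb x^*}_\gamma\le1$. Define $v\colon X\to\ell^2_n$ by $vx=(\ip{x,x_k^*})_k$, and let $K$ be the image of the unit ball of $X$ under $v$. Then $\nrm v\le1$, $w(K)\le1$ and $\tr(vu)=\sum_k\ip{x_k,x_k^*}$. Composing $v$ with a unitary operator does not change $\nrm v$ or $w(K)$. So, by the polar decomposition, we may assume that $D:=vu$ is positive, and it suffices to show that $\tr D\le26\nrm{\mb x}_{\sub}$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D$ and put $\lambda_i=0$ for $i>n$. Let $H_l$ be spanned by the orthonormal eigenvectors with indices $2^l\le i<2^{l+1}$. Apply Proposition \ref{prop:lowM} with $k_0=1$ and $k_l=2^{l-1}$ for $l\ge1$, and set
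\[
 F_l:=H_l\cap D^{-1}(G_l),\qquad F:=F_1\oplus\dots\oplus F_L .
\]
As $D$ leaves $H_l$ invariant, we have $\dim F_l\ge k_l$ for $l\geq 1$. Moreover $v$ maps $u(F)$ into $\bigoplus_lG_l$. Therefore
\[
 Tx:=\tfrac14\bigl(\sqrt{k_l}\,P_lvx\bigr)_{l=1}^L,\qquad x\in u(F),
\]
defines a contraction into the $\ell^1$-sum of the spaces $H_l$, which we view as a subspace of $L^1$.

Let $(f_j)_j$ be the union of orthonormal bases of the $F_l$ and put $y_j=uf_j$. Then $\mb y=\mb A\mb x$ for a matrix with orthonormal rows. A standard Gaussian vector $g_l$ in $F_l$ satisfies $\E\abs{g_l}\ge\sqrt{k_l/2}$ and $\abs{Dg_l}\ge\lambda_{2^{l+1}}\abs{g_l}$. So \eqref{eq:L1} gives
\[
 \nrm{\mb x}_{\sub}\ge\E\Bigl\|\sum_j\gamma_jTy_j\Bigr\|=\frac14\sum_{l=1}^L\sqrt{k_l}\;\E\abs{Dg_l}\ge\frac1{4\sqrt2}\sum_{l=1}^Lk_l\lambda_{2^{l+1}} .
\]
Since $\lambda_1\le\nrm u$, we conclude that
\[
 \tr D\le3\lambda_1+\sum_{l=1}^L2^{l+1}\lambda_{2^{l+1}}\le(3+16\sqrt2)\,\nrm{\mb x}_{\sub}\le 26\,\nrm{\mb x}_{\sub}.\qedhere
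\]
\end{proof}

\section{The Maurey extension problem}\label{sec:converse}

We will now answer question (a). We first treat a finite dimensional, quantitative form of the extension property and remove the uniformity afterwards.

Fix $p\in[1,2)$. Let $e_p(X)\in[0,\infty]$ be the least constant with the following property: if $E\subseteq Z\subseteq X$ are finite dimensional and $G$ is a finite dimensional subspace of an $L^p$-space, then every $T\colon E\to G$ has an extension $Z\to G$ of norm at most $e_p(X)\nrm T$. For an operator $T$ let $h(T)$ be the infimum of $\nrm A\nrm B$ over all factorizations $T=BA$ through a Hilbert space. Recall that $h$ is a norm.

\subsection*{From extension to factorization}
The following lemma is a quantitative form of a result in \cite{CN03}. We include a short proof, which uses the graph argument of Lindenstrauss and Tzafriri \cite{LT71}.

\begin{lemma}\label{lem:graph}
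Let $X$ be infinite dimensional with $e:=e_p(X)<\infty$. If $E\subseteq X$ is finite dimensional and $T\colon E\to L^p$, then $h(T)\le225\,e^2\nrm T$.
\end{lemma}

\begin{proof}
Assume $\nrm T=1$. By compactness we can write $T=BA$, where $A$ maps $E$ onto a Hilbert space $H$ and $\nrm A=\nrm B=h(T)^{1/2}=:a$. Dvoretzky's theorem, applied in a suitable subspace of finite codimension, gives $J\colon H\to X$ with
\[
 \abs f\le\nrm{Jf}\le2\abs f,\qquad\nrm x\le2\nrm{x+Jf},\qquad x\in E,\ f\in H .
\]
It follows that $\abs f\le3\nrm{x+Jf}$. The space $G:=\{(Bf,f):f\in H\}\subseteq L^p\oplus_pH$ is isometric to a subspace of an $L^p$-space. The operator
\[
 x+JAx\longmapsto(Tx,Ax)\in G,\qquad x\in E,
\]
has norm at most $5$. So it has an extension $(R_1,R_2)\colon E+J(H)\to G$ of norm at most $5e$. The definition of $G$ forces $R_1=BR_2$, and hence
\[
 Tx=R_1x+R_1JAx=BR_2x+R_1JAx,\qquad x\in E .
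\]
Both terms on the right factor through $H$. Thus $a^2=h(T)\le5ea+10ea$.
\end{proof}

\subsection*{The characterization of type $2$}

\begin{proposition}\label{prop:quant}
If $e_p(X)<\infty$, then $X$ has type $2$.
\end{proposition}

\begin{proof}
We may assume that $X$ is infinite dimensional.

\textbf{Step 1.} We show that $X$ has type $r$ for all $r<2$. Let $s$ be the supremum of the types of $X$ and suppose that $s<2$. By the Maurey--Pisier theorem \cite{MP76}, $X$ contains $2$-isomorphic copies of $\ell^s_n$ for all $n$. Averaging over signs shows that the identity $I\colon\ell^s_n\to\ell^p_n$ satisfies $h(I)\ge n^{1/p-1/2}$. Therefore
\[
 h(I)/\nrm I\ge n^{1/\max\{p,s\}-1/2}\to\infty,
\]
which contradicts Lemma \ref{lem:graph}.

\textbf{Step 2.} We show that there is a $C_1$ such that $h(T)\le C_1\nrm T$ for all finite dimensional $E\subseteq X$ and all $T\colon E\to L^1$. For $p=1$ this is Lemma \ref{lem:graph}. For $p>1$ we use Maurey's factorization theorem \cite{Ma74b} (see also \cite[Section 7.1]{AK16}). It states that an operator $T$ from a space with type $r>p$ into $L^1$ is a product $T_1T_0$, where $T_0$ maps into an $L^p$-space and $\nrm{T_1}\nrm{T_0}\le C\nrm T$. Here $C$ depends only on $p$, $r$ and the type constant. Now apply Lemma \ref{lem:graph} to $T_0$.

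\textbf{Step 3.} Let $\mb x\in X^n$, let $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$, and let $T$ be a contraction from $E=\spn\{y_j\}$ to $L^1$. By Step 2 there is an operator $S$ from $E$ to a finite dimensional Hilbert space with $\nrm{Ty}\le\abs{Sy}\le C_1\nrm y$. Since Hilbert spaces embed into $L^p$, we can extend $S$ to $\spn\{x_k\}$ with norm at most $C_2:=C_1e_p(X)$. By \eqref{eq:L1},
\[
 \tfrac12\nrm{(Ty_j)_j}^2_{\ell^2}\le\sum_j\abs{Sy_j}^2\le\sum_k\abs{Sx_k}^2\le C_2^2\sum_k\nrm{x_k}^2 .
\]
By Step 1 the space $X$ has nontrivial type, so Theorem \ref{thm:square} yields
\[
 \nrm{\mb x}_\gamma\lesssim\nrm{\mb x}_{\sub}\le\sqrt2\,C_2\Bigl(\sum_k\nrm{x_k}^2\Bigr)^{1/2}.
\]
This is Gaussian type $2$, which is equivalent to type $2$.
\end{proof}

We can now prove our main result. The passage to uniform bounds is a gliding hump argument of the kind used by Davis, Dean and Singer \cite{DDS68}.

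\begin{theorem}\label{thm:main}
Let $X$ be a Banach space and let $p\in[1,2)$. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ has type $2$.
\item $X$ has the Maurey extension property.
\item For all closed subspaces $E\subseteq X$ and $G\subseteq\ell^p$, every operator $E\to G$ extends to an operator $X\to G$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is Maurey's theorem, and (ii)$\Rightarrow$(iii) holds since $\ell^p$ has cotype $2$.

Suppose that $X$ does not have type $2$. Then no closed subspace $X'$ of finite codimension has type $2$, so $e_p(X')=\infty$ by Proposition \ref{prop:quant}. We can therefore choose inductively closed subspaces $X=X_1\supseteq X_2\supseteq\cdots$ of finite codimension, finite dimensional spaces $E_n\subseteq Z_n\subseteq X_n$ and $G_n\subseteq\ell^p$, and operators $T_n\colon E_n\to G_n$ such that:
\begin{itemize}
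\item $\nrm{T_n}\le2^{-n}$, and every extension $Z_n\to G_n$ of $T_n$ has norm at least $n$.
\item $\nrm z\le2\nrm{z+x}$ for $z\in Z_1+\dots+Z_n$ and $x\in X_{n+1}$.
\end{itemize}
Let $E$ be the closed span of the $E_n$. By the second condition the coordinate projections $Q_n\colon E\to E_n$ have norm at most $4$. Hence $Tx:=(T_nQ_nx)_n$ defines an operator from $E$ to the $\ell^p$-sum $G$ of the $G_n$, which is a closed subspace of $\ell^p$. Suppose that $\widetilde T\colon X\to G$ extends $T$. The $n$-th coordinate of $\widetilde T|_{Z_n}$ extends $T_n$, so $\nrm{\widetilde T}\ge n$ for all $n$. This is absurd, so (iii) fails.
\end{proof}

\section{A space with the Hilbert extension property which does not have type $2$}\label{sec:ext}

In this section we will show that Theorem \ref{thm:main} fails for $p=2$.

\subsection*{The general idea}
By Lemma \ref{lem:HB} we have to bound the sum of the squares of certain singular values. We divide these into very long consecutive groups. Our space is Hilbertian on all subspaces of the relevant dimension once a few coordinates are removed. This allows us to control each group by a Hilbert space-valued operator defined on the whole space. The smoothness of the dual norm is then used to combine these operators into one.

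\subsection*{The construction of the Banach space}
Define
\[
 n_j:=j+(3\cdot2^j)^{2(n_1+\dots+n_{j-1})},\qquad d_j:=9^{2n_{j+1}},\qquad j\ge1,
\]
so that $n_1=2$. The following space is a variant of Johnson's convexified Tsirelson space, and the arguments for its properties are of a familiar kind (see \cite{Jo80,CS89,Pi89}). We include the proof because we need a prescribed rate in (i).

\begin{proposition}\label{prop:tsirelson}
There is a Banach space $Y$ with a normalized $1$-unconditional basis such that:
\begin{enumerate}[(i)]
\item Every subspace of dimension at most $d_j$ that consists of finitely supported vectors with support in $(j,\infty)$ is $5$-isomorphic to a Hilbert space.
\item As a real space, $Y$ has an equivalent norm such that, for some $K\ge1$,
\[
 \tn{y+z}^2+\tn{y-z}^2\le2\tn y^2+K\tn z^2,\qquad y,z\in Y.
\]
\item $Y$ does not have cotype $2$.
\end{enumerate}
\end{proposition}

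\begin{proof}
Put $\phi(j)=(64d_j^4)^{d_j}$. Let $\mc S_0$ be the family of subsets of $\N$ with at most one element. Let $\mc S_{m+1}$ consist of the members of $\mc S_m$ and of all sets which, for some $j\ge1$, are contained in $(j,\infty)$ and are a union of at most $\phi(j)$ members of $\mc S_m$. Each $\mc S_m$ consists of finite sets and is closed under taking subsets. Let $Y$ be the completion of $c_{00}$ under the norm
\[
 \nrm y^2:=\sum_{m=0}^\infty2^{-m-1}[y]_m,\qquad[y]_m:=\sup_{A\in\mc S_m}\sum_{i\in A}\abs{y(i)}^2 .
\]
This is a $2$-convex lattice norm. If $y_1,\dots,y_r$ have disjoint supports in $(j,\infty)$ and $r\le\phi(j)$, then $[\sum_ky_k]_{m+1}\ge\sum_k[y_k]_m$. Hence
\begin{equation}\label{eq:disjoint}
 \frac12\sum_k\nrm{y_k}^2\le\Bigl\|\sum_ky_k\Bigr\|^2\le\sum_k\nrm{y_k}^2 .
\end{equation}

For (i), let $W$ be such a subspace. Let $y_1,\dots,y_d$ be an Auerbach basis of $W$ and put $e=\sum_k\abs{y_k}$, so that $\nrm e\le d$. Divide the unit disc into at most $64d^4$ sets of diameter at most $1/(2d^2)$. This partitions the support of $e$ into at most $\phi(j)$ sets $B$, on each of which every $y_k/e$ oscillates by at most $1/(2d^2)$. So each $y_k$ is within distance $1/(2d)$ of the span of the vectors $e\mb 1_B$. Thus there is a linear map $J$ from $W$ into this span with $\nrm{Jy-y}\le\frac12\nrm y$. By \eqref{eq:disjoint}, $W$ is $3\sqrt2$-isomorphic to a Hilbert space.

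For (ii), take disjointly supported vectors with $\nrm{y_1}\ge\nrm{y_2}\ge\cdots$. At least $j$ of the first $2j$ have support in $(j,\infty)$. So \eqref{eq:disjoint} gives $\nrm{y_{2j}}^2\le\frac2j\nrm{\sum_ky_k}^2$. Hence $Y$ satisfies a lower $3$-estimate and is therefore $4$-concave \cite[Theorem 1.f.7]{LT79}. A real $2$-convex and $4$-concave lattice has an equivalent norm with modulus of smoothness of power type $2$ \cite[Proposition 1.d.8 and Theorem 1.f.1]{LT79}. This is equivalent to the inequality in (ii), see \cite{BCL94}. The complex space is, as a real space, isomorphic to the direct sum of two copies of the real one.

For (iii), we first note that $\mc S_m$ is compact in $\{0,1\}^{\N}$. Indeed, suppose that sets $A_k\in\mc S_{m+1}\setminus\mc S_m$ converge to a nonempty set $A$. The corresponding integers $j$ are eventually smaller than $\min A$, so along a subsequence they are constant. By the compactness of $\mc S_m$, the $\phi(j)$ constituent sets converge along a further subsequence. Thus $A\in\mc S_{m+1}$.

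The continuous functions $A\mapsto\mb 1_A(i)$ on $\mc S_m$ tend to zero pointwise as $i\to\infty$, and hence weakly in $C(\mc S_m)$. By Mazur's theorem there is a finitely supported probability vector $q$ with $\sum_{i\in A}q(i)\le2^{-m}$ for all $A\in\mc S_m$. Then $y=\sqrt q$ satisfies $\sum_i\abs{y(i)}^2=1$ and $\nrm y^2\le2^{-m+1}$. Since the basis is normalized and $1$-unconditional, $Y$ does not have cotype $2$.
\end{proof}

For the rest of this section $Y$ is this space and $X:=Y^*$. By (ii), $Y$ is reflexive and has type $2$. By (iii), $X$ does not have type $2$.

\subsection*{The extension property}
The first of the next two lemmas controls one group of singular values, and the second will be used to combine the groups.

\begin{lemma}\label{lem:block}
Let $j\ge1$ and let $V,N\subseteq X$ be finite dimensional with $\dim V\le n_{j+1}$. There are a contraction $S$ from $X$ to a Hilbert space and a subspace $V'\subseteq V$ of codimension at most $j+\dim N$ such that $S$ has rank at most $n_{j+1}$, $S(N)=0$ and
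\[
 \abs{Sx}\ge\tfrac1{10}\nrm x,\qquad x\in V'.
\]
\end{lemma}

\begin{proof}
Let $V_0$ consist of the $x\in V$ whose first $j$ coordinates vanish. For each $x$ in a $\frac14$-net of the unit sphere of $V_0$, choose a finitely supported unit vector $y\in Y$ with support in $(j,\infty)$ and $\abs{\ip{y,x}}\ge\frac34$. These vectors span a space $W$ of dimension at most $d_j$, which is $\frac12$-norming for $V_0$. By Proposition \ref{prop:tsirelson}(i) there is an isomorphism $b\colon\ell^2_d\to W$ with $\nrm b\le1$ and $\nrm{b^{-1}}\le5$.

Its adjoint gives a contraction $A\colon X\to\ell^2_d$ with $\abs{Ax}\ge\frac1{10}\nrm x$ for $x\in V_0$. Put $V'=\{x\in V_0:Ax\perp A(N)\}$, and let $S$ be $A$ followed by the orthogonal projection onto $A(V')$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $W\subseteq Y$ be a subspace of dimension at most $d$ and let $0<\delta<1$. There is a subspace $N\subseteq X$ of dimension at most $(3/\delta)^{2d}$ such that
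\[
 \tn{y+z}^2\le(1+\delta)^2\bigl(\tn y^2+K\tn z^2\bigr)
\]
for all $y\in W$ and all $z\in Y$ that are annihilated by $N$.
\end{lemma}

\begin{proof}
Take a $\delta$-net of the $\tn\cdot$-unit sphere of $W$. For each $y_0$ in the net choose an element of $X$ whose real part is a norming functional for $y_0$. Let $N$ be the span of these elements. If $N$ annihilates $z$, then $\tn{y_0-z}\ge1$, and hence $\tn{y_0+z}^2\le1+K\tn z^2$. For $y\in W$ with $\tn y=1$ it follows that $\tn{y+z}\le\delta+(1+K\tn z^2)^{1/2}$. This implies the lemma by homogeneity.
\end{proof}

\begin{theorem}\label{thm:hilbertext}
The space $X$ has the Hilbert extension property, but it does not have type $2$.
\end{theorem}

\begin{proof}
Let $T$ be a contraction from a subspace $E\subseteq X$ to a Hilbert space. Let $u$ be associated to some $\mb x\in X^n$ with $\sum_k\nrm{x_k}^2\le1$, and put $F=u^{-1}(E)$. We claim that
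\begin{equation}\label{eq:claim}
 \nrm{Tu|_F}_{\HS}\le C
\end{equation}
with $C$ depending only on $Y$.

Let $s_1\ge s_2\ge\cdots$ be the singular values of $Tu|_F$, continued by zeros. Let $F_j\subseteq F$ be spanned by the first $\min\{n_{j+1},\dim F\}$ singular vectors. We construct operators $S_j$ of rank at most $n_{j+1}$ inductively. Let $W_j\subseteq Y$ be the sum of the ranges of $S_{j-2}^*,S_{j-4}^*,\dots$, so that $\dim W_j\le n_1+\dots+n_{j-1}$. Lemma \ref{lem:smooth}, applied to $W_j$ with $\delta=2^{-j}$, gives a space $N_j$ with $j+\dim N_j\le n_j$. Let $S_j$ and $V_j'$ be given by Lemma \ref{lem:block} for $V=u(F_j)$ and $N=N_j$.

The space $F_j':=F_j\cap u^{-1}(V_j')$ has codimension at most $n_j$ in $F_j$, and $\abs{Tuf}\le\nrm{uf}\le10\abs{S_juf}$ for $f\in F_j'$. Therefore
\begin{equation}\label{eq:group}
 \sum_{n_j<k\le n_{j+1}}s_k^2\le\nrm{Tu|_{F_j'}}_{\HS}^2\le100\,\nrm{S_ju}_{\HS}^2 .
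\end{equation}
The range of $S_j^*$ is annihilated by $N_j$. So, for finite sums over indices $j$ of one parity, repeated use of Lemma \ref{lem:smooth} gives
\[
 \tn{\textstyle\sum_jS_j^*h_j}^2\le K\prod_{j\ge1}(1+2^{-j})^2\sum_j\tn{S_j^*h_j}^2\lesssim\sum_j\abs{h_j}^2 .
\]
By duality $\sum_{j\ge1}\abs{S_jx}^2\le C'\nrm x^2$ for $x\in X$, with $C'$ depending only on $Y$. Hence $\sum_j\nrm{S_ju}_{\HS}^2\le C'$. Since $s_1,s_2\le1$, summing \eqref{eq:group} over $j$ proves \eqref{eq:claim}.

Define $\Phi(x)=C^{-1}\abs{Tx}$ for $x\in E$ and $\Phi(x)=0$ otherwise. If $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$ and $y_j\in E$, then the $j$-th row of $\mb A$ belongs to $F$. Thus \eqref{eq:claim} gives $\sum_j\Phi(y_j)^2\le1$. By Lemma \ref{lem:HB} there is a Hilbertian seminorm $\nrm\cdot_0\le4\nrm\cdot$ on $X$ with $\abs{Tx}\le C\nrm x_0$ for $x\in E$. Using the orthogonal projection onto the closure of $E$ in the associated Hilbert space, we extend $T$ to $X$ with norm at most $4C$.
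\end{proof}

\begin{remark}
Since $Y$ has type $2$, both $X$ and $X^*$ have the Hilbert extension property. In contrast, if a space and its dual both have the Maurey extension property, then the space is isomorphic to a Hilbert space by Theorem \ref{thm:main} and \cite{Kw72}.
\end{remark}

\section{A space without cotype $2$ into which all operators from $c_0$ are $2$-summing}\label{sec:fact}

In this final section we will answer question (c). This also shows that the passage to subspaces in Theorem \ref{thm:square} cannot be avoided. We work with real scalars until the proof of Theorem \ref{thm:DPR}, and we identify $\R^n$ with its dual.

\subsection*{The general idea}
The unit ball of our space will be generated by a small Hilbert ball and by sparse combinations of the columns of random matrices. There will be many blocks of very different dimensions, and the columns in all of them are indexed by the same set. Sparse combinations have small Gaussian width, which destroys cotype $2$ of the dual.

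To estimate a square function we split the coefficients according to their size. The large coefficients stay sparse under Gaussian averaging. The small ones have an almost isotropic covariance, whose square function is dominated by the first moment of a random column. For each column the intermediate coefficients essentially occur in one block only, so they fit into the Hilbert ball.

\subsection*{The random matrices}

\begin{lemma}\label{lem:dictionary}
There is an $n_*$ with the following property. If $n\ge n_*$ and $n^2\le N\le\exp(n^{1/8})$, then there is an $n\times N$ matrix $\Theta$, with columns $\theta_i$, for which the following hold. Here $b\in\R^N$ is called \emph{sparse} if it has at most $\sqrt n$ nonzero entries.
\begin{enumerate}[(i)]
\item $\abs{\Theta b}\le3\abs b$ for all sparse $b$.
\item For each subspace $F\subseteq\R^n$, with orthogonal projection $P_F$, there is a set $I_F$ of at most $n^4$ indices such that for all sparse $b$ vanishing on $I_F$
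\[
 \abs{P_F\Theta b}^2\le\Bigl(\frac{2\dim F}n+18\,n^{-1/4}\Bigr)\abs b^2 .
\]
\item $\frac1N\sum_{i}\abs{\ip{\theta_i,\xi}}\ge\frac12n^{-1/2}\abs\xi$ for all $\xi\in\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ have independent centred Gaussian entries of variance $1/n$. We show that each property holds with probability tending to one as $n\to\infty$, uniformly in $N$. A standard Gaussian $a\times a'$ matrix has norm larger than $\sqrt a+\sqrt{a'}+t$ with probability at most $e^{-t^2/2}$, see \cite[Theorem II.13]{DS01}. For a set $S$ of at most $\sqrt n$ indices, let $\Theta_S$ be the corresponding submatrix. There are at most $\exp(2n^{5/8})$ such sets, so (i) follows by taking $t=\sqrt n$.

For (ii), fix $F$ and call $S$ \emph{bad} if $\nrm{P_F\Theta_S}>(\dim F/n)^{1/2}+2n^{-1/8}$. Taking $t=n^{3/8}$, we see that the probabilities of the sets being bad sum to at most $e^{-1}$ for large $n$. Disjoint sets are bad independently. So the probability that there are $n^3$ pairwise disjoint bad sets is at most $e^{-n^3}$.

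The set of orthogonal projections on $\R^n$ has a $\frac1n$-net for the operator norm with at most $(3n)^{n^2}$ elements. With probability tending to one, no member of the net admits $n^3$ disjoint bad sets. For such a member let $I_F$ be the union of a maximal disjoint family of bad sets. Then $I_F$ has at most $n^4$ elements and no set disjoint from it is bad. A general $P_F$ is within $\frac1n$ of a member of the net, which necessarily has the same rank. Using (i), we obtain for the corresponding set $I_F$
\[
 \abs{P_F\Theta b}\le\bigl((\dim F/n)^{1/2}+3n^{-1/8}\bigr)\abs b
\]
for all sparse $b$ vanishing on $I_F$. This implies (ii).

For (iii), Lemma \ref{lem:symm} applied to the vectors $\sqrt n\,\theta_i/N$ gives
\[
 \E\sup_{\abs\xi\le1}\Bigl(\sqrt{2/\pi}\,\abs\xi-\frac{\sqrt n}N\sum_i\abs{\ip{\theta_i,\xi}}\Bigr)\le2\sqrt{n/N}\le2n^{-1/2}.
\]
The supremum is nonnegative. By Markov's inequality it is at most $\frac14$ with probability tending to one.
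\end{proof}

\subsection*{The construction of the Banach space}
Divide $\N$ into consecutive intervals $\Lambda_1,\Lambda_2,\dots$, where $\Lambda_m$ has $m$ elements. Choose integers $n_l\ge n_*$ with $n_{l+1}\ge n_l^{12}$, and put $N_m=\max_{l\in\Lambda_m}n_l^2$. We can arrange that
\begin{equation}\label{eq:parameters}
 m\le n_l^{1/4},\qquad\log N_m\le n_l^{1/8},\qquad l\in\Lambda_m .
\end{equation}
Indeed, take $n_{l+1}=n_l^{12}$ within $\Lambda_m$ and let the first of these integers be sufficiently large. For $l\in\Lambda_m$ let $\Theta_l$, with columns $\theta_{i,l}$, be the matrix of Lemma \ref{lem:dictionary} for $n=n_l$ and $N=N_m$.

An array $b=(b_{i,l})$, with $i\le N_m$ and $l\in\Lambda_m$, is called sparse if each $b_l=(b_{i,l})_i$ has at most $\sqrt{n_l}$ nonzero entries. We write $\Theta b=(\Theta_lb_l)_{l\in\Lambda_m}$. For such arrays, and for $x=(x_l)_l\in\bigoplus_{l\in\Lambda_m}\R^{n_l}$, define
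\[
 \nrm b_*^2:=\sum_i\Bigl(\frac1m\sum_{l\in\Lambda_m}b_{i,l}^4\Bigr)^{1/2},\qquad\nrm x_h^2:=\frac1{\sqrt m}\sum_{l\in\Lambda_m}\abs{x_l}^2 .
\]
Let $X_m$ be $\bigoplus_{l\in\Lambda_m}\R^{n_l}$ with the norm whose unit ball is the convex hull of the set of \emph{generators}
\[
 \{\Theta b:b\text{ is sparse},\ \nrm b_*\le1\}\cup\{x:\nrm x_h\le1\}.
\]
For the rest of this section $X$ is the $\ell^2$-sum of the spaces $X_m$. It is separable and reflexive. We denote the component of $x\in X$ in $X_m$ by $x(m)$.

\begin{proposition}\label{prop:factor}
There is a $C>0$ such that for every contraction $T$ from $X$ to an $L^1$-space and all $\mb x\in X^n$
\[
 \nrm{(Tx_k)_k}_{\ell^2}\le C\Bigl(\sum_k\nrm{x_k}^2\Bigr)^{1/2}.
\]
\end{proposition}

\begin{proof}
We may assume that $\sum_k\nrm{x_k}^2\le1$ and that only finitely many $m$ occur.

\textbf{Step 1.} We first reduce to generators. Each $x_k$ is a finite convex combination $\sum_j\lambda_jx_{k,j}$ of vectors whose $m$-th component is $\nrm{x_k(m)}$ times a generator. Since $\abs{Tx_k}^2\le\sum_j\lambda_j\abs{Tx_{k,j}}^2$, we may replace $x_k$ by the vectors $\sqrt{\lambda_j}\,x_{k,j}$. So we may assume that
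\[
 x_k(m)=\Theta b^{k,m}+h^{k,m},\qquad\sum_{k,m}\bigl(\nrm{b^{k,m}}_*^2+\nrm{h^{k,m}}_h^2\bigr)\le1,
\]
with all $b^{k,m}$ sparse.

We will split $\mb x$ into five parts. For four of them we bound the $\gamma$-norm, which suffices by \eqref{eq:L1}. Note that
\begin{equation}\label{eq:hilbertpart}
 \nrm{\mb y}_\gamma^2=\sum_m\nrm{(y_k(m))_k}_\gamma^2,\qquad\nrm{(y_k(m))_k}_\gamma^2\le\sum_k\nrm{y_k(m)}_h^2 .
\end{equation}
This takes care of the first part, which consists of the $h^{k,m}$.

Put $M_m=\sum_k\nrm{b^{k,m}}_*^2$, so that $\sum_mM_m\le1$. We discard the $m$ with $M_m=0$. For $l\in\Lambda_m$ define
\[
 p_{i,l}:=\frac1{M_m}\sum_k(b^{k,m}_{i,l})^2,\qquad\tau_l:=\sum_ip_{i,l}.
\]
The triangle inequality gives $\sum_i(\frac1m\sum_lp_{i,l}^2)^{1/2}\le1$. Consequently
\begin{equation}\label{eq:p}
 \frac1m\sum_{l\in\Lambda_m}\tau_l^2\le1,\qquad\tau_l\le\sum_i\max_{l'\in\Lambda_m}p_{i,l'}\le\sqrt m .
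\end{equation}
We call $(i,l)$ \emph{large} if $p_{i,l}>\sqrt{m/n_l}$, \emph{small} if $p_{i,l}\le n_l^{-5}$, and \emph{intermediate} otherwise. We split each $b^{k,m}$ accordingly. The three pieces are again sparse.

\textbf{Step 2.} We estimate the large and the intermediate entries for fixed $m$. By \eqref{eq:p}, for each $l$ there are at most $\sqrt{n_l}$ large pairs $(i,l)$. So every linear combination of the large pieces is sparse, and the square of the $\gamma$-norm of their contribution is at most
\[
 \E\Bigl\|\sum_k\gamma_kb^{k,m}\Bigr\|_*^2\le\sum_i\Bigl(\frac1m\sum_l3M_m^2\,p_{i,l}^2\Bigr)^{1/2}\le\sqrt3\,M_m .
\]
If $(i,l)$ and $(i,l')$ are intermediate and $l<l'$, then by \eqref{eq:parameters}
\[
 p_{i,l'}\le\sqrt{m/n_{l'}}\le\tfrac12n_l^{-5}<\tfrac12p_{i,l}.
\]
Hence the sum of $p_{i,l}$ over all intermediate pairs is at most $2\sum_i\max_lp_{i,l}\le2\sqrt m$. By Lemma \ref{lem:dictionary}(i) and \eqref{eq:hilbertpart}, the square of the $\gamma$-norm of their contribution is at most $18M_m$.

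\textbf{Step 3.} We split the contribution of the small entries into two parts. For $l\in\Lambda_m$ let $u_l\colon\ell^2_n\to\R^{n_l}$ map $e_k$ to the image under $\Theta_l$ of the small piece of $b_l^{k,m}$. Let $F\subseteq\R^{n_l}$ be a subspace. We use Lemma \ref{lem:dictionary}(i) for the entries in $I_F$, and Lemma \ref{lem:dictionary}(ii) for the others. With \eqref{eq:parameters} and \eqref{eq:p} this gives
\begin{align*}
 \nrm{P_Fu_l}_{\HS}^2&\le18M_m\,n_l^4\,n_l^{-5}+2M_m\tau_l\Bigl(\frac{2\dim F}{n_l}+18n_l^{-1/4}\Bigr)\\
 &\le4M_m\tau_l\frac{\dim F}{n_l}+\frac{54M_m}{\sqrt m}.
\end{align*}
Let $F$ be spanned by the eigenvectors of $u_lu_l^*$ with eigenvalue larger than $8M_m\tau_l/n_l$. Then the first term in the last line is at most half of the left-hand side. Therefore
\[
 \nrm{P_Fu_l}_{\HS}^2\le\frac{108M_m}{\sqrt m},\qquad\nrm{P_{F^\perp}u_l}^2\le\frac{8M_m\tau_l}{n_l}.
\]
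Let $R_l$ be the orthogonal projection of $\ell^2_n$ onto the sum of the ranges of all $u_{l'}^*$ with $l'<l$, including those from earlier intervals. Its rank is at most $\sum_{l'<l}n_{l'}\le n_l^{3/4}$. Write
\[
 u_l=u_l'+u_l'',\qquad u_l':=P_Fu_l+P_{F^\perp}u_lR_l,\qquad u_l'':=P_{F^\perp}u_l(I-R_l).
\]
By \eqref{eq:parameters} and \eqref{eq:p} we have $\nrm{u_l'}_{\HS}^2\le116M_m/\sqrt m$. So, by \eqref{eq:hilbertpart}, the vectors $(u_l'e_k)_l$ contribute at most $116M_m$ to the square of the $\gamma$-norm for each $m$.

\textbf{Step 4.} It remains to treat the vectors $x_k'':=(u_l''e_k)_l$. The range of $(u_l'')^*$ lies in the range of $R_{l+1}-R_l$, so these ranges are mutually orthogonal. Hence for every $\xi=(\xi_l)_l$
\[
 \sum_k\ip{x_k'',\xi}^2=\sum_l\abs{(u_l'')^*\xi_l}^2\le8\sum_m\sum_{l\in\Lambda_m}M_m\tau_l\frac{\abs{\xi_l}^2}{n_l}.
\]
Let $i_m$ be uniformly distributed on $\{1,\dots,N_m\}$, independently of the signs $\varepsilon_l$. Define a random vector $z\in X$ by
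\[
 z(m):=\bigl(\varepsilon_l\sqrt{M_m\tau_l}\;\theta_{i_m,l}\bigr)_{l\in\Lambda_m}.
\]
Then $z(m)=\Theta b$ for a sparse $b$ with $\nrm b_*^2\le M_m$, by \eqref{eq:p}. So $\nrm z\le1$. Khintchine's inequality, Minkowski's inequality and Lemma \ref{lem:dictionary}(iii) yield
\[
 \E\abs{\ip{z,\xi}}\ge\frac1{\sqrt2}\Bigl(\sum_m\sum_{l\in\Lambda_m}M_m\tau_l\bigl(\E\abs{\ip{\theta_{i_m,l},\xi_l}}\bigr)^2\Bigr)^{1/2}\ge\frac18\Bigl(\sum_k\ip{x_k'',\xi}^2\Bigr)^{1/2}.
\]
On the finite dimensional space under consideration we can write $(Tx)(\omega)=\ip{x,\xi(\omega)}$. Integrating the last inequality over $\omega$, we obtain
\[
 \nrm{(Tx_k'')_k}_{\ell^2}\le8\,\E\nrm{Tz}_{L^1}\le8 .
\]
Since $\sum_mM_m\le1$, adding the five parts finishes the proof.
\end{proof}

\subsection*{The failure of cotype $2$}

\begin{proposition}\label{prop:nocotype}
There is a $c>0$ such that the Gaussian cotype $2$ constant of $X_m^*$ is at least $c\,m^{1/4}$ for all $m$.
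\end{proposition}

\begin{proof}
Let $e_{l,r}$, for $l\in\Lambda_m$ and $r\le n_l$, be the unit vectors. Put
\[
 x_{l,r}=\frac{e_{l,r}}{\sqrt{n_l}}\in X_m,\qquad y_{l,r}=\frac{e_{l,r}}{m\sqrt{n_l}}\in X_m^*,
\]
so that $\sum_{l,r}\ip{x_{l,r},y_{l,r}}=1$. The Gaussian sum of the $y_{l,r}$ is $\xi=(g_l/(m\sqrt{n_l}))_l$, with $g_l$ a standard Gaussian vector in $\R^{n_l}$. We estimate its norm by testing on the generators. First,
\[
 \E\sup_{\nrm x_h\le1}\ip{x,\xi}^2=\sqrt m\sum_l\frac{\E\abs{g_l}^2}{m^2n_l}=m^{-1/2}.
\]
Next, if $b$ is sparse and $\nrm b_*\le1$, then $\frac1m\sum_l\abs{b_l}^2\le1$ and $\sum_i\abs{b_{i,l}}\le n_l^{1/4}\abs{b_l}$. Hence
\[
 \ip{\Theta b,\xi}^2\le\frac1m\sum_ln_l^{-1/2}\max_i\ip{\theta_{i,l},g_l}^2 .
\]
Since $\abs{\theta_{i,l}}\le3$, the expectation of the right-hand side is at most a constant times $\max_ln_l^{-1/2}\log N_m$. This is at most $m^{-1/2}$ by \eqref{eq:parameters}. Thus $\nrm{\mb y}_\gamma\lesssim m^{-1/4}$.

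Now consider the random vector $(\varepsilon_l\theta_{i,l})_{l\in\Lambda_m}$, with $i$ uniformly distributed and independent of the signs. Its values are generators. Let $\mb z$ be the list of these values, each multiplied by the square root of its probability. Then $\sum_j\nrm{z_j}^2\le1$, and by Lemma \ref{lem:dictionary}(iii) we have for every $\eta\in X_m^*$
\[
 \sum_j\ip{z_j,\eta}^2=\sum_l\frac1{N_m}\sum_i\ip{\theta_{i,l},\eta_l}^2\ge\frac14\sum_{l,r}\ip{x_{l,r},\eta}^2 .
\]
So $\mb x=\mb A\mb z$ with $\nrm{\mb A}\le2$. If $C_m$ is the Gaussian cotype $2$ constant of $X_m^*$, then
\[
 1=\sum_j\ip{z_j,(\mb A^{T}\mb y)_j}\le\Bigl(\sum_j\nrm{(\mb A^T\mb y)_j}^2\Bigr)^{1/2}\le2C_m\nrm{\mb y}_\gamma\lesssim C_m\,m^{-1/4}.\qedhere
\]
\end{proof}

Combining the two propositions, we arrive at the answer to question (c).

\begin{theorem}\label{thm:DPR}
Over either scalar field there is a separable reflexive Banach space $X$ such that:
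\begin{enumerate}[(i)]
\item Every operator from $X$ to an $L^1$-space factors through a Hilbert space.
\item Every operator from $c_0$, or from a $C(K)$-space, to $X^*$ is $2$-summing.
\item $X^*$ does not have cotype $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the complex case we take the complexification of $X$. It inherits Proposition \ref{prop:factor} by splitting vectors and operators into real and imaginary parts. Statement (iii) follows from Proposition \ref{prop:nocotype}, since cotype $2$ implies Gaussian cotype $2$.

For (i), let $T\colon X\to L^1$ be a contraction and let $\mb y=\mb A\mb x$ with $\nrm{\mb A}\le1$. By Minkowski's inequality and Proposition \ref{prop:factor},
\[
 \Bigl(\sum_j\nrm{Ty_j}^2\Bigr)^{1/2}\le\nrm{(Ty_j)_j}_{\ell^2}\le\nrm{(Tx_k)_k}_{\ell^2}\le C\Bigl(\sum_k\nrm{x_k}^2\Bigr)^{1/2}.
\]
Now apply Lemma \ref{lem:HB} with $\Phi(x)=C^{-1}\nrm{Tx}$.

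For (ii), let $S\colon\ell^\infty_d\to X^*$ be a contraction and put $T=S^*|_X$. Take $a_k\in\ell^\infty_d$ with $\max_i\sum_k\abs{a_k(i)}^2\le1$, and take $x_k\in X$ with $\sum_k\nrm{x_k}^2\le1$. By the Cauchy--Schwarz inequality,
\[
 \Bigl|\sum_k\ip{x_k,Sa_k}\Bigr|\le\sum_{i=1}^d\Bigl(\sum_k\abs{(Tx_k)(i)}^2\Bigr)^{1/2}\le C .
\]
So the $2$-summing norm of $S$ is at most $C$, independently of $d$. Every finite dimensional subspace of $c_0$ or $C(K)$ lies in a subspace that is $2$-isomorphic to some $\ell^\infty_d$, so (ii) follows.
\end{proof}

\begin{remark}
By (ii), unconditionally convergent series in $X^*$ have square summable norms. So Theorem \ref{thm:DPR} also recovers Talagrand's result that the Orlicz property does not imply cotype $2$.
\end{remark}

\begin{remark}
Two variants of our questions are not decided here. We do not know whether one may restrict Theorem \ref{thm:main}(iii) to the single target $G=\ell^p$. Nor do we know whether $X^*$ has cotype $2$ if every operator from $X$ into an arbitrary space with cotype $2$ factors through a Hilbert space.
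\end{remark}

\begin{thebibliography}{HNVW17}

\bibitem[AK16]{AK16} F. Albiac and N.J. Kalton, \emph{Topics in Banach space theory}, 2nd ed., Springer, 2016.

\bibitem[BCL94]{BCL94} K. Ball, E.A. Carlen and E.H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, \emph{Invent. Math.} 115 (1994), 463--482.

\bibitem[CN03]{CN03} P.G. Casazza and N.J. Nielsen, The Maurey extension property for Banach spaces with the Gordon--Lewis property and related structures, \emph{Studia Math.} 155 (2003), 1--21.

\bibitem[CS89]{CS89} P.G. Casazza and T.J. Shura, \emph{Tsirelson's space}, Lecture Notes in Math. 1363, Springer, 1989.

\bibitem[DDS68]{DDS68} W.J. Davis, D.W. Dean and I. Singer, Complemented subspaces and $\Lambda$ systems in Banach spaces, \emph{Israel J. Math.} 6 (1968), 303--309.

\bibitem[DPR72]{DPR72} E. Dubinsky, A. Pe\l czy\'nski and H.P. Rosenthal, On Banach spaces $X$ for which $\Pi_2(\mathcal L_\infty,X)=B(\mathcal L_\infty,X)$, \emph{Studia Math.} 44 (1972), 617--648.

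\bibitem[DS01]{DS01} K.R. Davidson and S.J. Szarek, Local operator theory, random matrices and Banach spaces, in \emph{Handbook of the geometry of Banach spaces I}, North-Holland, 2001, 317--366.

\bibitem[HNVW17]{HNVW17} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach spaces II}, Springer, 2017.

\bibitem[Jo80]{Jo80} W.B. Johnson, Banach spaces all of whose subspaces have the approximation property, in \emph{Special topics of applied mathematics}, North-Holland, 1980, 15--26.

\bibitem[KLW23]{KLW23} N.J. Kalton, E. Lorist and L. Weis, Euclidean structures and operator theory in Banach spaces, \emph{Mem. Amer. Math. Soc.} 288 (2023), no. 1433.

\bibitem[Kw72]{Kw72} S. Kwapie\'n, Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients, \emph{Studia Math.} 44 (1972), 583--595.

\bibitem[LeT91]{LeT91} M. Ledoux and M. Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.

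\bibitem[LT71]{LT71} J. Lindenstrauss and L. Tzafriri, On the complemented subspaces problem, \emph{Israel J. Math.} 9 (1971), 263--269.

\bibitem[LT79]{LT79} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer, 1979.

\bibitem[Ma74a]{Ma74a} B. Maurey, Un th\'eor\`eme de prolongement, \emph{C. R. Acad. Sci. Paris S\'er. A} 279 (1974), 329--332.

\bibitem[Ma74b]{Ma74b} B. Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque 11, 1974.

\bibitem[MP76]{MP76} B. Maurey and G. Pisier, S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach, \emph{Studia Math.} 58 (1976), 45--90.

\bibitem[MP86]{MP86} V.D. Milman and G. Pisier, Banach spaces with a weak cotype $2$ property, \emph{Israel J. Math.} 54 (1986), 139--158.

\bibitem[Pi82]{Pi82} G. Pisier, Holomorphic semigroups and the geometry of Banach spaces, \emph{Ann. of Math.} 115 (1982), 375--392.

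\bibitem[Pi89]{Pi89} G. Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge University Press, 1989.

\bibitem[PT86]{PT86} A. Pajor and N. Tomczak-Jaegermann, Subspaces of small codimension of finite-dimensional Banach spaces, \emph{Proc. Amer. Math. Soc.} 97 (1986), 637--642.

\bibitem[Su20]{Su20} J. Su\'arez de la Fuente, A weak Hilbert space that is a twisted Hilbert space, \emph{J. Inst. Math. Jussieu} 19 (2020), 855--867.

\bibitem[Ta92]{Ta92} M. Talagrand, Cotype and $(q,1)$-summing norm in a Banach space, \emph{Invent. Math.} 110 (1992), 545--556.

\bibitem[Ve15]{Ve15} R. Vershynin, Estimation in high dimensions: a geometric perspective, in \emph{Sampling theory, a renaissance}, Birkh\"auser, 2015, 3--66.

\end{thebibliography}

\end{document}
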